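\documentclass[a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{geometry}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Elements of order $17$ in Tate--Shafarevich groups]{On elements of order $17$ in Tate--Shafarevich groups of elliptic curves}
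\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the question for which primes $p$ there are infinitely many elliptic curves over $\qq$ whose Tate--Shafarevich group has an element of order $p$. The known infinite families all have $p\le 13$. We give a criterion which turns a single congruence modulo $p$ between two elliptic curves into infinitely many such quadratic twists. It needs no information about ranks. Instead, the Cassels--Tate pairing is computed by specializing a Galois extension of $\qq(t)$ and following the inertia group at one auxiliary prime. As an application, we show that the curve $y^2+xy=x^3-8x+27$ has infinitely many quadratic twists whose Tate--Shafarevich group contains $(\zz/17\zz)^2$.
\end{abstract}
\maketitle

\section{Introduction}

The Tate--Shafarevich group $\Sha(E)$ of an elliptic curve $E/\qq$ classifies the torsors under $E$ which have points over every completion of $\qq$. Heuristics of Delaunay (\cite{Del}) predict that every prime number divides its order for a great many curves $E$, and individual examples with fairly large prime divisors can be found by computation. It is much harder to make a given prime occur infinitely often.

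\begin{question}
\label{ques:main}
Let $p$ be a prime number. Are there infinitely many elliptic curves $E/\qq$, up to isomorphism over $\qq$, such that $\Sha(E)$ has an element of order $p$?
\end{question}

The answer is known to be positive for several small primes, the largest of which is $13$. As far as we know, it has not been settled for any $p>13$. In fact, it is open whether infinitely many primes occur even once, see \cite{BC}.

In this paper we answer Question \ref{ques:main} for $p=17$. Our examples are quadratic twists of one curve, which is distinguished by the following property.

\begin{defi}
Two elliptic curves $E$ and $E'$ over $\qq$ are called {\it $p$-congruent} if the Galois modules $E[p]$ and $E'[p]$ are isomorphic.
\end{defi}

A congruence survives when both curves are twisted by the same quadratic character. Rational points on a twist of $E'$ therefore give torsors under the corresponding twist of $E$. If $E$ and $E'$ are not isogenous, there is no visible reason for these torsors to be trivial, which suggests the following special case of Question \ref{ques:main}.

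\begin{question}
\label{ques:twists}
Let $E$ and $E'$ be $p$-congruent and not isogenous. Does $E$ have infinitely many quadratic twists $E^d$ with $\Sha(E^d)[p]\ne 0$?
\end{question}

We will give a positive answer under hypotheses which are easy to test for a given pair of curves.

\subsection*{Earlier constructions}
We briefly review the methods by which elements of prescribed order have been produced, and indicate which ideas are used below.

\subsubsection*{Isogenies}
For $p\in\{2,3,5,7,13\}$, the group $\Sha(E)[p]$ is known to be arbitrarily large, see Cassels (\cite{Cas}), Kramer (\cite{Kra}), Fisher (\cite{Fis01}) and Matsuno (\cite{Mat}). These are exactly the primes for which $X_0(p)$ has genus $0$, and the proofs use families of curves with a rational $p$-isogeny. Arbitrary primes can be reached if one lets the base field grow with $p$ (e.g., \cite{CS}), or if one passes to abelian varieties whose dimension grows with $p$ (e.g., \cite{FS}).

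\subsubsection*{Visibility}
The idea of explaining elements of $\Sha(E)$ by points on a congruent curve is due to Mazur, see \cite{CM} and \cite{AS}, and see \cite{Shi} for recent work combining it with twists. The elements obtained in this way are usually shown to be non-zero by bounding the rank of $E$. In Question \ref{ques:twists}, this would mean bounding the rank of $E^d$ for infinitely many $d$ in the sparse set where $E'^d$ is known to have enough points. We avoid this step.

\subsubsection*{Pairings in families}
Elements of a Tate--Shafarevich group can also be shown to be non-zero by a reciprocity obstruction, and such obstructions can be followed along a family; compare Colliot-Th\'el\`ene and Poonen (\cite{CP}). We use the Cassels--Tate pairing, applied to the two points on a family of twists constructed by Mestre (\cite{Mes}, see also \cite{ST}). The pairing turns out to be a triple product involving a class which measures the failure of the congruence modulo $p^2$. This is an instance of the way in which the pairing depends on an extension of Galois modules, as studied by Morgan and Smith (\cite{MS}). To see that the triple product varies, we use a curve on $E'\times E'$ which exists only modulo a certain prime. That such curves produce ramification in the cohomology of the symmetric square is the principle behind the work of Flach (\cite{Fla}) and Mildenhall (\cite{Mild}).

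\section{Structure and main results}

Section \ref{sec:prereq} collects what we need about Kummer cocycles, the Cassels--Tate pairing and specializations of function field extensions. In Section \ref{sec:crit} we prove our general criterion for Question \ref{ques:twists} (Theorem \ref{thm:crit}). Its essential hypothesis is the existence of a prime $\ell\equiv 1 \bmod 4$ modulo which $E'$ has $j$-invariant $1728$, and at which the Frobenius traces of $E$ and $E'$ differ modulo $p^2$. In Section \ref{sec:17} we verify the hypotheses for a $17$-congruent pair found by Cremona, with $\ell=61$. This gives:

\begin{theorem}
\label{thm:main}
Let $E$ be the elliptic curve $y^2+xy=x^3-8x+27$. There are infinitely many squarefree integers $d$ such that $\Sha(E^d)$ contains a subgroup isomorphic to $(\zz/17\zz)^2$ on which the Cassels--Tate pairing is non-degenerate. In particular, Question \ref{ques:main} has a positive answer for $p=17$.
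\end{theorem}

The proof is unconditional. It does not settle Question \ref{ques:main} for any prime $p>17$, and it does not show that infinitely many primes occur. The reason is explained in Remark \ref{rem:limits}.

\section{Prerequisites}
\label{sec:prereq}

Throughout, $p$ is an odd prime. We write $G_k$ for the absolute Galois group of a field $k$. Cochains are continuous and inhomogeneous, and $\partial$ denotes the coboundary operator.

\subsection{Twists and Kummer cocycles}
\label{sec:kummer}

Let $E$ be an elliptic curve over a field $k$ of characteristic $0$, let $d\in k^\times$, and let $\chi\colon G_k\to\{\pm1\}$ be the character of $k(\sqrt d)/k$. We identify $E^d(\overline k)$ with $E(\overline k)$, equipped with the action $\sigma\cdot R=\chi(\sigma)\sigma(R)$. A {\it Kummer cocycle} with values in $E^d[n]$ is a cocycle of the form $\sigma\mapsto\sigma\cdot R-R$ with $nR\in E^d(k)$. These are exactly the cocycles whose class lies in the image of $E^d(k)/nE^d(k)$. For $k=\qq$, the $p$-Selmer group consists of the classes in $H^1(\qq,E^d[p])$ which are represented by a Kummer cocycle over every completion. It surjects onto $\Sha(E^d)[p]$. Since $p$ is odd, the real place can always be ignored.

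For an odd prime $v$, we put
$$k_v=\qq_v^{\mathrm{ur}}(\sqrt v),\qquad H_v=\Gal(k_v/\qq_v)\cong\widehat\zz\times\zz/2\zz .$$
The field $k_v$ contains all quadratic extensions of $\qq_v$, and
\begin{equation}
\label{eq:H2}
H^2(H_v,T)=0\quad\text{for every finite $H_v$-module $T$ of $p$-power order.}
\end{equation}
If $v\ne p$ and $E/\qq_v$ has good reduction, then $E(k_v)$ is $p$-divisible and contains all $p$-power torsion. Hence every Kummer cocycle of $G_{\qq_v}$ with values in $E^d[p^n]$ factors through $H_v$, for any $d\in\qq_v^\times$.

\begin{lemma}
\label{lem:good}
Let $E$ and $E'$ be elliptic curves over $\qq_v$ with good reduction, and let $d\in\qq_v^\times$. If $v=p$, assume that $\qq_v(\sqrt d)/\qq_v$ is unramified. Then any isomorphism of Galois modules $E'^d[p]\to E^d[p]$ takes Kummer cocycles to Kummer cocycles.
\end{lemma}

\begin{proof}
Suppose first that $v\ne p$. If $\qq_v(\sqrt d)/\qq_v$ is unramified, then both twists have good reduction, and the Kummer classes are the unramified classes. Otherwise inertia acts on $E^d[p]$ through a non-trivial quadratic character. Then $H^0(\qq_v,E^d[p])=0$, and so $H^1(\qq_v,E^d[p])=0$ by local duality and the Euler characteristic formula.

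If $v=p$, both twists have good reduction, and the Kummer classes are those which come from the flat cohomology of the $p$-torsion group scheme over $\zz_p$. Since $p>2$, the given isomorphism extends to these group schemes by Raynaud's theorem (\cite[Corollaire 3.3.6]{Ray}).
\end{proof}

\subsection{The Cassels--Tate pairing}

Let $E/\qq$ be an elliptic curve. The Cassels--Tate pairing is an alternating pairing $\Sha(E)\times\Sha(E)\to\qq/\zz$. We use its description in terms of the Weil pairing $e\colon E[p]\times E[p]\to\mu_p$, see \cite[Chapter I, \S6]{Milne} or \cite[\S12.2]{PS}. The overall sign depends on conventions and is irrelevant for us.

\begin{theorem}
\label{thm:ct}
Let $a,b\in Z^1(G_\qq,E[p])$ represent classes in the $p$-Selmer group. Let $\tilde a\in C^1(G_\qq,E[p^2])$ and $\varepsilon\in C^2(G_\qq,\mu_p)$ be cochains with $p\tilde a=a$ and $\partial\varepsilon=\partial\tilde a\cup b$. For each prime $v$, choose an embedding $\overline\qq\to\overline\qq_v$ and a Kummer cocycle $\tilde a_v\in Z^1(G_{\qq_v},E[p^2])$ such that $p\tilde a_v$ is the restriction of $a$. Then the Cassels--Tate pairing of the images of $a$ and $b$ in $\Sha(E)$ equals
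$$\sum_v\inv_v\big((\tilde a-\tilde a_v)\cup b-\varepsilon\big).$$
\end{theorem}

Each summand is independent of the choice of $\tilde a_v$. Indeed, two choices differ by a Kummer cocycle with values in $E[p]$, and such a cocycle is orthogonal to $b$ under local duality.

\subsection{Function field extensions}
\label{sec:spec}

Let $F=\qq(t)$, let $\Omega/F$ be a finite Galois extension with group $\Gamma$, and let $\mathcal O$ be the integral closure of $\qq[t]$ in $\Omega$. We allow $\Omega$ to contain irrational constants. Let $t_0\in\qq$ be a value which is not a branch point, and let $k$ be $\qq$ or $\qq_v$. By a {\it $\overline k$-point above $t_0$} we mean a ring homomorphism $\omega\colon\mathcal O\to\overline k$ with $\omega(t)=t_0$. The group $\Gamma$ permutes these points simply transitively. Hence there is a unique homomorphism
$$\varphi_\omega\colon G_k\to\Gamma\quad\text{with}\quad\sigma\circ\omega=\omega\circ\varphi_\omega(\sigma).$$
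Call $t_0$ {\it Hilbertian} if $\mathcal O/(t-t_0)$ is a field. In that case, all $\overline\qq_v$-points above $t_0$ are obtained from a single $\overline\qq$-point by composing it with embeddings $\overline\qq\to\overline\qq_v$. We will use two standard facts.

\begin{itemize}
\item[i)] (Hilbert's irreducibility theorem, \cite[\S3.4]{Serre}.) The integers which are not Hilbertian have density zero.
\item[ii)] (Krasner's lemma.) Let $\omega$ be a $\overline\qq_v$-point above $t_0$. If $t_1\in\qq$ is $v$-adically close enough to $t_0$, then $t_1$ is not a branch point, and there is a $\overline\qq_v$-point $\omega_1$ above $t_1$ such that $\varphi_{\omega_1}=\varphi_\omega$ and such that $\omega_1$ and $\omega$ agree on $\Omega\cap\overline\qq$.
\end{itemize}

Finally, we recall Faddeev's exact sequence, see \cite[Part I, \S9]{GMS}.

\begin{theorem}
\label{thm:faddeev}
Let $N$ be a finite $G_\qq$-module and $n\ge1$. Then the residue maps give an exact sequence
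$$0\to H^n(\qq,N)\to H^n(F,N)\to\bigoplus_\fq H^{n-1}(\qq[t]/\fq,N(-1))\to0,$$
where $\fq$ runs through the maximal ideals of $\qq[t]$.
\end{theorem}

\section{Quadratic twists of congruent curves}
\label{sec:crit}

\subsection{A general criterion}

For a prime $\ell$ of good reduction, we write $a_\ell(E)=\ell+1-\#E(\ff_\ell)$.

\begin{theorem}
\label{thm:crit}
Let $p$ be an odd prime, and let $E$ and $E'$ be $p$-congruent elliptic curves over $\qq$ with good reduction at $p$. Let $E'$ be given by $y^2=x^3+Ax+B$, where $A$ and $B$ are integers prime to $p$. Assume the following.
\begin{itemize}
\item[a)] For every prime $v$ at which $E$ or $E'$ has bad reduction, the group of $\qq_v$-points of the quadratic twist of $E'$ by $-AB$ is $p$-divisible.
\item[b)] There is a prime $\ell\equiv1\bmod 4$ of good reduction for $E$ such that $\ell\nmid A$, $\ell\mid B$, $\ell^2\nmid B$ and $a_\ell(E)\not\equiv a_\ell(E')\bmod p^2$.
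\end{itemize}
Put
$$D(t)=-AB\,(t^2+1)\big(B^2(t^4+t^2+1)^3+A^3t^4(t^2+1)^2\big).$$
Then there is a positive integer $m$, prime to $\ell$, with the following property. For all $t_0\in m\zz$ with $t_0^2\equiv-1\bmod\ell$, apart from a set of density zero, the group $\Sha(E^{D(t_0)})$ has a subgroup $(\zz/p\zz)^2$ on which the Cassels--Tate pairing is non-degenerate. Infinitely many pairwise non-isomorphic twists of $E$ arise in this way.
\end{theorem}

The proof occupies the rest of this section, and we keep the notation and the assumptions of the theorem. Note that $\ell\ne p$, and that $E'$ has good reduction at $\ell$.

\subsection{Construction of a function field extension}

We fix an isomorphism of Galois modules $E'[p]\cong E[p]$ and denote both modules by $M$. Let $e$ be the Weil pairing on $M$ which comes from $E$, and let $L=\qq(E[p^2],E'[p^2])$. Let $V$ be the module of endomorphisms of $M$ of trace zero, and let $N=\Sym^2M$. For $X\in V$, the expression $e(Xw,w')$ is symmetric in $w$ and $w'$. It therefore defines a perfect Galois equivariant pairing
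\begin{equation}
\label{eq:pairing}
V\times N\to\mu_p,\qquad(X,ww')\mapsto e(Xw,w').
\end{equation}

Choose an isomorphism of abelian groups $\theta\colon E'[p^2]\to E[p^2]$ which is the identity on $M$. For $\sigma\in G_\qq$, the map $\sigma\theta\sigma^{-1}-\theta$ vanishes on $M$ and takes values in $M$. So there is a unique endomorphism $\xi(\sigma)$ of $M$ such that
\begin{equation}
\label{eq:xi}
(\sigma\theta\sigma^{-1}-\theta)(R)=\xi(\sigma)(pR)\quad\text{for all }R\in E'[p^2].
\end{equation}
The automorphism $\theta^{-1}\sigma\theta\sigma^{-1}$ has determinant $1+p\tr\xi(\sigma)$. On the other hand, its determinant is $1$, because $\sigma$ has the same determinant on $E[p^2]$ and on $E'[p^2]$. Thus $\xi$ is a cocycle with values in $V$. Formula \eqref{eq:xi} remains valid when both Galois actions are twisted by the same quadratic character.

\begin{lemma}
\label{lem:xi}
A class $z\in H^1(\qq_\ell,N)$ satisfies $\inv_\ell(\xi\cup z)=0$ if and only if it is unramified.
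\end{lemma}

\begin{proof}
The cocycle $\xi$ is unramified at $\ell$, since $L$ is. If it were a coboundary on $G_{\qq_\ell}$, we could modify $\theta$ to a $G_{\qq_\ell}$-equivariant isomorphism, and the Frobenius traces would agree modulo $p^2$. So its class in $H^1(\qq_\ell,V)$ is non-zero by assumption b).

Next, Frobenius does not act on $M$ as a scalar. Indeed, a $2\times2$ matrix $\lambda+pX$ over $\zz/p^2\zz$, with $\lambda$ a unit, has trace $2\lambda+p\tr X$ and determinant $\lambda^2+p\lambda\tr X$. Its trace is thus determined by $\lambda$ and its determinant, and we would again contradict b). It follows that $H^0(\qq_\ell,V)$ is one-dimensional, and hence so is $H^1_{\mathrm{ur}}(\qq_\ell,V)$. The latter group is therefore spanned by $\xi$. By local duality, its annihilator under \eqref{eq:pairing} is $H^1_{\mathrm{ur}}(\qq_\ell,N)$.
\end{proof}

We now recall Mestre's construction. In $F=\qq(t)$, put
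\begin{equation}
\label{eq:u}
u=t^2(t^2+1),\qquad x=-\frac{B(u+1)}{Au},\qquad\text{so that}\quad u=-\frac{B}{Ax+B}.
\end{equation}
Writing $f(X)=X^3+AX+B$, one checks that
$$f(t^2x)=t^6f(x)\qquad\text{and}\qquad f(x)=\frac{D(t)}{A^4t^6(t^2+1)^4}.$$
Let $y$ be a square root of $f(x)$, let $F'=F(y)=F(\sqrt{D})$, and let $\chi$ be the character of $F'/F$. The polynomial $D$ has simple zeros at $t=\pm\sqrt{-1}$, so it does not become a square after extending constants. The points
$$P=(x,y),\qquad Q=(t^2x,t^3y)$$
of $E'(F')$ are $F$-rational points of the twist $E'^D$. We note that $D(0)=-AB^3$ is non-zero, and that $P$ specializes to the origin at $t=0$.

Choose $P_1,Q_1\in E'(\overline F)$ with $p^2P_1=P$ and $pQ_1=Q$. Using the action of $G_F$ twisted by $\chi$, define
$$a'(\sigma)=\sigma\cdot P_1-P_1,\qquad a=pa',\qquad b(\sigma)=\sigma\cdot Q_1-Q_1,\qquad\tilde a=\theta\circ a'.$$
Then $a$ and $b$ are cocycles with values in $M\otimes\chi$, and $\tilde a$ is a cochain with values in $E^D[p^2]$ such that $p\tilde a=a$. Since $a'$ is a cocycle, \eqref{eq:xi} gives
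$$\partial\tilde a(\sigma,\tau)=\sigma\cdot\theta(a'(\tau))-\theta(\sigma\cdot a'(\tau))=\xi(\sigma)(\sigma\cdot a(\tau)),$$
that is, $\partial\tilde a=\xi\cup a$. Let $a\cup b\in Z^2(G_F,N)$ be the cup product formed with the multiplication $M\times M\to N$; the two twists by $\chi$ cancel. By the definition of \eqref{eq:pairing}, we have an equality of cochains
\begin{equation}
\label{eq:triple}
\partial\tilde a\cup b=\xi\cup(a\cup b).
\end{equation}

\begin{prop}
\label{prop:omega}
There are a cochain $\gamma\in C^1(G_F,N)$ and a finite Galois extension $\Omega/F$ containing $LF'$ such that:
\begin{itemize}
\item[i)] $\partial\gamma=a\cup b$;
\item[ii)] $a'$, $b$ and $\gamma$ factor through $\Gamma=\Gal(\Omega/F)$;
\item[iii)] $\Omega/F'$ is unramified above every maximal ideal of $\qq[t]$.
\end{itemize}
\end{prop}

\begin{proof}
The curve $E'$ is constant, so $a'$ and $b$ vanish on every inertia subgroup of $G_{F'}$ above a maximal ideal $\fq$ of $\qq[t]$. Hence the residues of $a\cup b$ vanish over $F'$. Since $[F':F]=2$ is prime to $p$, they vanish over $F$ as well. By Theorem \ref{thm:faddeev}, the class of $a\cup b$ comes from $H^2(\qq,N)$. Over $\qq((t))$, the curve $E'^D$ has good reduction and $P$ lies in the kernel of reduction, which is a divisible group. So the class of $a$ is trivial over $\qq((t))$. As $H^2(\qq,N)$ injects into $H^2(\qq((t)),N)$, the class of $a\cup b$ is zero. Choose $\gamma$ as in i), so that
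\begin{equation}
\label{eq:gamma}
\gamma(\sigma\tau)=\gamma(\sigma)+\sigma\gamma(\tau)-a(\sigma)\,(\sigma\cdot b(\tau)).
\end{equation}

Let $I\subset G_F$ be an inertia group above $\fq$, and let $I'=I\cap G_{F'}$. For $\sigma\in I'$ and $\tau\in G_F$, formula \eqref{eq:gamma} gives $\gamma(\tau\sigma)=\gamma(\tau)+\tau\gamma(\sigma)$ and $\gamma(\sigma\tau)=\gamma(\sigma)+\gamma(\tau)$. The same holds for the conjugates of $I'$, and it follows that
\begin{equation}
\label{eq:conj}
\gamma(\tau\sigma\tau^{-1})=\tau\gamma(\sigma).
\end{equation}
So $\gamma|_{I'}$ is a homomorphism, equivariant for the decomposition group. Since $\Hom(I',N)=\Hom(I,N)$, it defines an element of $H^0(\qq[t]/\fq,N(-1))$, which is zero for almost all $\fq$. By Theorem \ref{thm:faddeev} with $n=1$, we may subtract a cocycle from $\gamma$ so that all these elements vanish. Then, by \eqref{eq:conj}, $\gamma$ vanishes on all the groups $I'$. Consequently $a'$, $b$ and $\gamma$ are invariant under right multiplication by the closed normal subgroup generated by these groups. Being continuous, they factor through a finite quotient of $G_F$ in which all $I'$ are trivial. Since the $I'$ also fix $LF'$, this gives $\Omega$.
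\end{proof}

\subsection{The pairing in specializations}

By Proposition \ref{prop:omega}, the finite branch points of $\Omega/F$ are zeros of $D$ and have ramification index $2$. We specialize at integers, so that the branch point at infinity plays no role, and we keep the completions at the exceptional primes fixed by Krasner's lemma, as in the proof of \cite[Proposition 4.2]{KK}. Only the prime $\ell$ is left free.

Let $S$ be a finite set of primes which contains $2$, $p$, $\ell$ and the primes of bad reduction of $E$ and $E'$. By Proposition \ref{prop:omega}\,iii), we may enlarge $S$ so that the integral closure of $\zz[S^{-1}][t]$ in $\Omega$ is \'etale over its integral closure in $F'$. For each $v\in S\setminus\{\ell\}$, fix a $\overline\qq_v$-point $\omega_v^0$ above $0$. By Section \ref{sec:spec}, there is a positive integer $m$, composed of primes in $S\setminus\{\ell\}$, such that for every $t_0\in m\zz$ and every $v\in S\setminus\{\ell\}$ we have $D(t_0)\in-AB\cdot(\qq_v^\times)^2$, and there is a $\overline\qq_v$-point $\omega_v$ above $t_0$ with
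\begin{equation}
\label{eq:krasner}
\varphi_{\omega_v}=\varphi_{\omega_v^0}\qquad\text{and}\qquad\omega_v|_L=\omega_v^0|_L .
\end{equation}
We also fix an embedding of $L$ into $\qq_\ell^{\mathrm{ur}}\subset k_\ell$. From now on, all $\overline\qq_\ell$-points are assumed to extend this embedding.

Let $t_0\in m\zz$ and $d=D(t_0)$. The points $P$ and $Q$ specialize to two points of $E'^d(\qq)$, well defined up to a common sign. Their Kummer classes, viewed in $H^1(\qq,E^d[p])$, belong to the $p$-Selmer group of $E^d$. Indeed, they vanish at the bad primes of $E$ and $E'$ by assumption a), and Lemma \ref{lem:good} applies at all other primes. We denote by $\langle t_0\rangle\in\frac1p\zz/\zz$ the Cassels--Tate pairing of their images in $\Sha(E^d)$.

\begin{prop}
\label{prop:formula}
There is a constant $C$ with the following property. Let $t_0\in m\zz$ be Hilbertian, and let $\omega_\ell$ be a $\overline\qq_\ell$-point above $t_0$. Then
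$$\langle t_0\rangle=C+\inv_\ell(\xi\cup z),$$
where $z\in Z^1(G_{\qq_\ell},N)$ is a cocycle which agrees with $\gamma\circ\varphi_{\omega_\ell}$ on $G_{k_\ell}$.
\end{prop}

\begin{proof}
Let $\omega$ be a $\overline\qq$-point above $t_0$. We use $\omega|_L$ to identify torsion points and roots of unity, and we pull back all our cochains along $\varphi_\omega$ without changing their names. Specialization along $\omega$ is a homomorphism $E'(\Omega)\to E'(\overline\qq)$ compatible with $\varphi_\omega$, so $a'$ and $b$ become Kummer cocycles for the specializations of $P$ and $Q$. By \eqref{eq:triple}, we may take $\varepsilon=-\xi\cup\gamma$ in Theorem \ref{thm:ct}. Thus $\langle t_0\rangle=\sum_v\lambda_v$, where
$$\lambda_v=\inv_v\big((\tilde a-\tilde a_v)\cup b+\xi\cup\gamma\big).$$
The term $\lambda_v$ depends only on $\varphi_{\omega_v}$ and $\omega_v|_L$, where $\omega_v$ is the composite of $\omega$ with the chosen embedding into $\overline\qq_v$. Since $t_0$ is Hilbertian, we can prescribe each $\omega_v$ arbitrarily among the points above $t_0$.

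For $v\in S\setminus\{\ell\}$, we take $\omega_v$ as in \eqref{eq:krasner}. Then $\lambda_v$ is independent of $t_0$, and we let $C$ be the sum of these terms.

Let $v\notin S$. Since $t_0$ is an integer, the choice of $S$ shows that the image of $\omega_v$ lies in an unramified extension of $\qq_v(\sqrt d)$, and hence in $k_v$. So $\varphi_{\omega_v}$ factors through $H_v$. The same is true of $\tilde a_v$ by Section \ref{sec:kummer}. Hence $\lambda_v=0$ by \eqref{eq:H2}.

At $v=\ell$, both curves have good reduction, so $\xi$, $a'$, $\tilde a$, $b$ and $\tilde a_\ell$ factor through $H_\ell$. Only $\gamma$ may fail to do so. By \eqref{eq:H2}, there is a cochain $\gamma_0\in C^1(H_\ell,N)$ with $\partial\gamma_0=a\cup b$, and necessarily $\gamma_0(1)=0$. Then $z=\gamma-\gamma_0$ is a cocycle of $G_{\qq_\ell}$ which agrees with $\gamma$ on $G_{k_\ell}$. Moreover, $(\tilde a-\tilde a_\ell)\cup b+\xi\cup\gamma_0$ is a $2$-cocycle of $H_\ell$, and hence a coboundary. Therefore $\lambda_\ell=\inv_\ell(\xi\cup z)$.
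\end{proof}

\subsection{Inertia at the auxiliary prime}

It remains to show that the ramification of $z$ depends on $t_0$. Let $i\in\zz_\ell$ be either of the two square roots of $-1$.

\begin{prop}
\label{prop:inertia}
There are two different homomorphisms $c_0,c_1\colon G_{k_\ell}\to N$ with the following property. Let $t_0$ be an integer with $D(t_0)\ne0$, and let $\omega$ be a $\overline\qq_\ell$-point above $t_0$. Then the restriction of $\gamma\circ\varphi_\omega$ to $G_{k_\ell}$ equals $c_0$ if $t_0\equiv\pm1\bmod\ell$, and equals $c_1$ if $t_0\equiv i\bmod\ell$.
\end{prop}

\begin{proof}
Write $k=k_\ell$ and $\pi=\sqrt\ell$. The ring of integers $R$ of $k$ is a strictly henselian discrete valuation ring with uniformizer $\pi$, and $B=\beta\pi^2$ with a unit $\beta$.

{\it First step: A regular model.}
Let $\mathcal E$ be the smooth Weierstrass model of $E'$ over $R$. Its special fiber $\overline{\mathcal E}$ is the curve $y^2=x^3+Ax$. Using the point $P$, we identify the function field of $\mathcal E$ with the subfield $k(x,y)=k(u,y)$ of $kF'=k(t,y)$. Since $D$ is not a square in $k(t)$, we have $[k(t,y):k(u,y)]=4$.

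Let $\mathcal X\to\mathcal E$ be the blow-up of the point $(0,0)$ of $\overline{\mathcal E}$. The maximal ideal of this point is $(y,\pi)$, because $x(A+x^2)=y^2-B$. The scheme $\mathcal X$ is regular. Its special fiber is reduced, and consists of the exceptional curve $X_0$ and the strict transform $X_1\cong\overline{\mathcal E}$. Put $r=\pi/y$. Then $r$ is a coordinate on $X_0\cong\mathbb P^1$, and $X_0$ meets $X_1$ at $r=0$. Near a point of $X_0$ with $r\ne\infty$, the curve $X_0$ is given by $y=0$, and
$$x=y^2\,\frac{1-\beta r^2}{A+x^2},\qquad u=-\frac{B}{y^2-x^3}=-\frac{\beta r^2}{1-x^3/y^2}.$$
So $u$ is regular at these points and restricts to $-\beta r^2$ on $X_0$. At the points of $X_1\setminus X_0$, the function $1/x$ is regular, and \eqref{eq:u} shows that $u$ is regular there and vanishes on $X_1$.

Let $\mathcal X^\circ\subset\mathcal X$ be the open set on which $u$ is regular; it contains $X_1$. Consider the subscheme of $\mathcal X^\circ\times\mathbb A^1$ defined by
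$$t^2(t^2+1)=u,\qquad t(2t^2+1)\ \text{invertible}.$$
It is \'etale over $\mathcal X^\circ$, and so it is a regular integral scheme with function field $kF'$ and reduced special fiber. The preimage of $X_1$ consists of two copies of $X_1$, given by $t=i$ and $t=-i$. We remove the second copy and call the resulting scheme $\mathcal W$. The special fiber of $\mathcal W$ has exactly two irreducible components:
\begin{itemize}
\item the {\it complete} curve $W_1\cong\overline{\mathcal E}$, on which $t=i$;
\item the preimage $W_0$ of $X_0$, which is an open part of the irreducible curve $t^2(t^2+1)=-\beta r^2$.
\end{itemize}

Now let $t_0$ and $\omega$ be as in the statement. Since $\sqrt{D(t_0)}\in k$, the point $\omega$ gives values $x_0,y_0\in k$ of $x$ and $y$, and $Ax_0+B=-B/u(t_0)$. If $t_0\equiv i\bmod \ell$, then $\ell$ divides $u(t_0)$. So $x_0$ is not in the maximal ideal of $R$, and $(x_0,y_0)$ does not reduce to $(0,0)$. If $t_0\equiv\pm1\bmod\ell$, then $u(t_0)$ is a unit. So $\ell$ divides $x_0$, it divides $y_0^2=x_0^3+Ax_0+B$ exactly once, and $\pi/y_0$ is a unit. In both cases $t_0(2t_0^2+1)$ is a unit, as $\ell\ge5$. Hence $(x_0,y_0,t_0)$ extends to a section $\operatorname{Spec}R\to\mathcal W$. This section meets the special fiber in $W_1\setminus W_0$ in the first case, and in $W_0\setminus W_1$ in the second.

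{\it Second step: Definition of $c_0$ and $c_1$.}
Let $U$ be the set $M\times M\times N$ with the group law
$$(w_1,w_2,n)(w_1',w_2',n')=(w_1+w_1',\,w_2+w_2',\,n+n'-w_1w_2').$$
It contains $N$ as a central subgroup. The group $G_{kF'}$ acts trivially on $M\otimes\chi$, so by \eqref{eq:gamma} the map
$$\rho=(a,b,\gamma)\colon G_{kF'}\to U$$
is a homomorphism. Since $t$ is regular on $\mathcal W$, Proposition \ref{prop:omega}\,iii) shows that $\rho$ is unramified on the generic fiber of $\mathcal W$. Since $\mathcal E$ is an elliptic curve over $R$ and $\ell\ne p$, the homomorphisms $a$ and $b$ are also unramified along $W_0$ and $W_1$. So $\rho$ maps the inertia group of $W_j$ into $N$, for $j=0,1$.

The element $\pi$ is a uniformizer along $W_j$. Hence the restriction of $\rho$ to this inertia group factors through the Kummer character $G_{kF'}\to G_k\to\mu_p$ of $\sqrt[p]{\pi}$. In other words, there is a homomorphism $c_j\colon G_k\to N$ such that the homomorphism $\rho_j=\rho\cdot c_j^{-1}$ is unramified along $W_j$. By purity of the branch locus (\cite[Expos\'e X, \S3]{SGA1}), $\rho_j$ defines an \'etale $U$-torsor on $\mathcal W\setminus W_{1-j}$. This torsor is trivial along every section over $R$, because $R$ is strictly henselian. Applying this to the sections found in the first step, we see that $\gamma\circ\varphi_\omega$ restricts to $c_1$, respectively $c_0$, on $G_k$.

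{\it Third step: The two homomorphisms are different.}
Suppose that $c_0=c_1$. Then $\rho_1$ is unramified along both components, and by purity it defines an \'etale $U$-torsor on all of $\mathcal W$. We restrict this torsor to $W_1$. The fundamental group of the elliptic curve $W_1$ over $\overline\ff_\ell$ is abelian. So $\rho_1$ maps a decomposition group $G_1\subset G_{kF'}$ of $W_1$ onto an abelian subgroup of $U$.

At the generic point of $W_1$, the point $P$ reduces to the generic point $\overline P$ of $\overline{\mathcal E}$. The point $Q=(t^2x,t^3y)$ reduces to $\iota(\overline P)$, where $\iota$ is the automorphism $(x,y)\mapsto(-x,-iy)$ of $\overline{\mathcal E}$. Identifying $M$ with $\overline{\mathcal E}[p]$, we conclude that $a$ maps $G_1$ onto $M$, and that $b=\iota\circ a$ on $G_1$. Two elements $(w,\iota w,n)$ and $(w',\iota w',n')$ of $U$ commute if and only if $w\,\iota(w')=w'\,\iota(w)$ in $N$. So this identity holds for all $w,w'\in M$. Taking $w'=\iota(w)$ and using $\iota^2=-1$, we obtain
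$$w^2+\iota(w)^2=0\quad\text{in }\Sym^2M,\ \text{for all }w\in M.$$
But $\iota$ has trace $0$ and determinant $1$ on $M$, so it is not a scalar. Hence $w$ and $\iota(w)$ are linearly independent for some $w$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Recall that $G_{k_\ell}$ has index $2$ in the inertia group of $\qq_\ell$. A class in $H^1(\qq_\ell,N)$ is therefore unramified if and only if it vanishes on $G_{k_\ell}$.

Choose $t_1\in m\zz$ with $t_1\equiv1\bmod\ell$ such that $t_1$ and $-t_1$ are both Hilbertian. By Proposition \ref{prop:inertia}, the cocycles $z$ which Proposition \ref{prop:formula} attaches to $t_1$ and to $-t_1$ differ by an unramified class. So $\langle-t_1\rangle=\langle t_1\rangle$ by Lemma \ref{lem:xi}. On the other hand, replacing $t_1$ by $-t_1$ changes neither the twist nor the point $P$, and it replaces $Q$ by $-Q$. Thus $\langle-t_1\rangle=-\langle t_1\rangle$, and we get $\langle t_1\rangle=0$.

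Now let $t_0\in m\zz$ be Hilbertian with $t_0^2\equiv-1\bmod\ell$. By Proposition \ref{prop:inertia}, the cocycles attached to $t_0$ and to $t_1$ differ by a ramified class. Proposition \ref{prop:formula} and Lemma \ref{lem:xi} give $\langle t_0\rangle=\langle t_0\rangle-\langle t_1\rangle\ne0$. Since the Cassels--Tate pairing is alternating, the images of $P$ and $Q$ generate a subgroup $(\zz/p\zz)^2$ of $\Sha(E^{D(t_0)})$ on which it is non-degenerate.

Finally, let $q\equiv1\bmod4$ be a prime outside $S$ which does not divide $AB$. By a further congruence condition, we can arrange that $q$ divides $t_0^2+1$ exactly once. The last factor of $D(t_0)$ is then congruent to $B^2$ modulo $q$, so $q$ divides $D(t_0)$ exactly once, and $E^{D(t_0)}$ has bad reduction at $q$. As $q$ can be arbitrarily large, we obtain infinitely many non-isomorphic twists.
\end{proof}

\section{Application: The prime $17$}
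\label{sec:17}

We use the following congruence. It was discovered by Cremona, and proofs can be found in \cite{Bil} and \cite{CF}; see also \cite{Fis21}.

\begin{theorem}
\label{thm:cremona}
The elliptic curves
\begin{align*}
E\ &:\ y^2+xy=x^3-8x+27,\\
E'&:\ y^2+xy=x^3+8124402\,x-11887136703,
\end{align*}
of conductors $3675$ and $47775$, are $17$-congruent.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We verify the assumptions of Theorem \ref{thm:crit} for this pair, with $p=17$. The two equations have discriminants
$$\Delta(E)=-3^5\cdot5^2\cdot7^2,\qquad\Delta(E')=-3^2\cdot5^2\cdot7^2\cdot13^{17},$$
so both curves have good reduction outside $\{3,5,7,13\}$. The usual invariants of $E'$ are
\begin{align*}
c_4&=-389971295=-5\cdot7\cdot19\cdot41\cdot14303,\\
c_6&=10271071068335=5\cdot7\cdot11\cdot61\cdot437346011 .
\end{align*}
We take $A=-27c_4$ and $B=-54c_6$. Since $14303\equiv6$ and $437346011\equiv16$ modulo $17$, both are prime to $17$.

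We next check assumption a). Let $E''$ be the twist of $E'$ by $-AB$. For $v\ne17$, the group $E''(\qq_v)$ is $17$-divisible as soon as $17$ divides neither the Tamagawa number at $v$ nor the number of non-singular $\ff_v$-points of the reduction. For $v\in\{3,5,7\}$, the latter number is at most $13$. The $j$-invariant $c_4^3/\Delta(E')$ has valuation at least $-2$ at these primes, so the Tamagawa number is at most $4$.

Modulo $13$, we have $x^3+Ax+B=(x-\alpha)^2(x+2\alpha)$ with $\alpha\in\ff_{13}^\times$, because $13$ divides $\Delta(E')$ but not $c_4$. Thus $A\equiv-3\alpha^2$, $B\equiv2\alpha^3$ and $-AB\equiv6\alpha^5$. The tangents at the node of the reduction of $E''$ are rational if and only if $3\alpha\cdot6\alpha^5=2\,(3\alpha^3)^2$ is a square. This is not the case, as $2$ is not a square modulo $13$. So $E''$ has non-split multiplicative reduction at $13$, with $14$ non-singular points and Tamagawa number at most $2$. This proves a).

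For assumption b), we take $\ell=61$. We have $c_4\equiv-3$ and $437346011\equiv45$ modulo $61$. So $61$ does not divide $A$ and divides $B$ exactly once. Counting points gives
$$a_{61}(E)=-7,\qquad a_{61}(E')=10 .$$
(The reduction of $E'$ is $y^2=x^3+3^4x$, and $61=5^2+6^2$.) These traces agree modulo $17$, as they must, but not modulo $17^2$. Theorem \ref{thm:crit} now applies and yields the assertion.
\end{proof}

\begin{remark}
The twists obtained in this way are $E^{D(t_0)}$ with $t_0\equiv\pm11\bmod61$ and $t_0$ sufficiently divisible by finitely many other primes. We do not determine their ranks, and we do not show that their Tate--Shafarevich groups are finite.
\end{remark}

\begin{remark}
\label{rem:limits}
Theorem \ref{thm:crit} holds for every odd prime $p$, but assumption b) forces $E$ and $E'$ to be non-isogenous. The Frey--Mazur conjecture predicts that non-isogenous $p$-congruent curves over $\qq$ exist for only finitely many $p$, and we know of no example with $p>17$; compare \cite{CF} and \cite{Fis21}. To answer Question \ref{ques:main} for all primes along these lines, one would therefore need a different source for the two Selmer classes.
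\end{remark}

\end{document}
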